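\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{qn}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sec}{Sec}

\begin{document}
\title{A negatively curved manifold without harmonic projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Hadamard $3$-manifold of sectional curvature at most $-1$ from which every coarsely Lipschitz harmonic map to a real hyperbolic space is constant. Its curvature can be made to tend to $-\infty$ at any prescribed rate. We can also arrange that every harmonic function with at most a prescribed rate of growth is constant. Thus no upper curvature bound guarantees non-constant harmonic functions of any given growth. The case of bounded functions contradicts a conjecture of Greene and Wu.
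\end{abstract}
\maketitle

\section{Introduction}
Problem 38 in Yau's list \cite{yau} asks for a non-constant bounded holomorphic function on every complete simply connected K\"ahler manifold with $\Sec\leq-1$. To\v{s}i\'c \cite{tosic} proposed a Riemannian version for pinched Hadamard manifolds, in which one looks for a harmonic map to $\HH^2$. The maps he constructs in \cite{tosic,tosic2} are harmonic projections: they stay within bounded distance of nearest-point retractions. Like the harmonic quasi-isometries of Benoist and Hulin \cite{bh}, they are \emph{coarsely Lipschitz}, meaning that for some constant $L_f$,
\begin{equation}\label{eq:coarse}
\dist(f(p),f(q))\leq L_f(1+\dist(p,q))\quad\text{for all }p,q.
\end{equation}
Some control of this kind must be part of the problem, because every non-compact manifold has many harmonic functions \cite{gw-embedding}. Under the one-sided curvature hypothesis of Yau, the problem is the following.

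\begin{qn}\label{qn:main}
Let $M$ be a Hadamard manifold with $\Sec\leq-1$. Is there a non-constant coarsely Lipschitz harmonic map $M\to\HH^2$?
\end{qn}

A bounded harmonic function followed by a geodesic is a coarsely Lipschitz harmonic map. So a positive answer would follow from the conjecture of Greene and Wu \cite{gw}, stated as Conjecture 1.2 in \cite{atu}. It predicts non-constant bounded harmonic functions whenever $\Sec\leq-c/r^2$ outside a compact set, where $c>0$ and $r$ is the distance from a base point.

Such functions exist in pinched curvature by Anderson \cite{anderson} and Sullivan \cite{sullivan}, and under weaker lower curvature bounds by Hsu \cite{hsu}. On surfaces with $\Sec\leq -1$ they exist by Kendall \cite{kendall-surface}. Ancona \cite{ancona} and Borb\'ely \cite{borbely} found $3$-manifolds with $\Sec\leq-1$ on which the Dirichlet problem at infinity is unsolvable, but their examples still carry many bounded harmonic functions \cite{atu}. The recent preprint \cite{openai} gives a counterexample to Yau's problem in a large dimension, with a conclusion about holomorphic functions.

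We answer Question \ref{qn:main} in the negative, and show that no stronger upper bound on the curvature changes the answer.

\begin{thm}\label{thm:main}
Let $k,\psi:[0,\infty)\to[1,\infty)$ be non-decreasing functions. There is a Hadamard $3$-manifold $M$ with a base point $o$ such that $\Sec\leq-k(r)$, where $r=\dist(o,\cdot)$, and such that
\begin{enumerate}
\item for every $m$, every coarsely Lipschitz harmonic map $M\to\HH^m$ is constant;
\item every harmonic function $h:M\to\RR$ with $\sup|h|/\psi(r)<\infty$ is constant.
\end{enumerate}
\end{thm}

The case $k=\psi=1$ of (2) already contradicts the Greene--Wu conjecture. The theorem allows $\psi$ to be, for instance, a tower of exponentials. Part (1) rules out harmonic projections with values in hyperbolic space.

\begin{cor}\label{cor:main}
On the manifold $M$ of Theorem \ref{thm:main}, no unbounded coarsely Lipschitz map $M\to\HH^m$ is at bounded distance from a harmonic map.
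\end{cor}

This applies to the nearest-point retraction onto any unbounded convex set, followed by any quasi-isometric embedding of that set into $\HH^m$. It also applies to the $1$-Lipschitz diffeomorphism $M\to\HH^3$ given by the exponential maps.

By Kendall's theorem, three is the lowest possible dimension, and we do not treat higher ones. The targets in (1) cannot be replaced by all Hadamard manifolds, since the identity of $M$ is harmonic.

\subsection{Outline}
We build $M$ one ball at a time. Each stage extends the metric so that Brownian motions started at distant points end up with almost the same law.

Most of the work is done in regions with metric $g_{\HH^2}+\varphi^2dy^2$, where $\varphi$ is convex on each sheet $\{y=\mathrm{const}\}$. If $\varphi$ grows very fast, Brownian motion follows its gradient and hardly changes sheet. This way of steering Brownian motion comes from \cite{ancona,borbely}. It is not enough by itself, because gradient lines of a convex function move apart. The new ingredient is a \emph{fold}, which changes the foliation by sheets. There are four steps.
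\begin{enumerate}
\item In \S\ref{sec:transport} we show that a measure carried by a line in each sheet can be translated or rotated rigidly, with an arbitrarily small error in total variation.
\item In \S\ref{sec:moves} we construct three further moves. We can split a measure among the sheets, let it diffuse along the line, and fold it. The fold turns a density on a half-line into its even extension to the whole line.
\item Suppose that two measures are concentrated at positions $0$ and $n$ on the line. After a fold at $0$, the second is concentrated at $\pm n$. Now let both diffuse for a time of order $\delta^2$. Whichever way the first one moves, it approaches half of the second. This gains a distance of order $\delta$, while the curvature costs only $O(\delta^2)$. In \S\ref{sec:merge} we split and repeat until the measures merge.
\item In \S\ref{sec:extension} and \S\ref{sec:proof} we bring measures from the boundary of an arbitrary ball onto a common line, and apply step (3).
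\end{enumerate}
Two features of step (3) give the full strength of the theorem. The merging takes place within distance $O(n+1)$, however small the permitted error, which is why $k$ and $\psi$ can be arbitrary. Also, one of the two measures only takes short steps, which lets us handle maps into $\HH^m$.

\section{Preliminaries and notation}\label{sec:prelim}
Brownian motion is the diffusion generated by $\Delta$. The notation $A\lesssim B$ means $A\leq CB$ for a constant $C$, and $A\approx B$ means $A\lesssim B\lesssim A$. For a compact subset $K$ of a Riemannian manifold, $\dist_K$ is the infimum of the lengths of connecting paths in $K$.

\subsection{Sweeping measures}
\begin{dfn}
Let $\mu,\nu$ be finite positive measures on $K$. We write $\mu\prec\nu$ \emph{in $K$ up to $\eps$} if
\[
\int u\,d\mu\leq\int u\,d\nu+\eps
\]
for all continuous $u:K\to[-1,1]$ that are subharmonic in the interior of $K$.
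\end{dfn}
For harmonic $u$ this bounds the absolute value of the difference. The relation persists when $K$ is enlarged. It is transitive and can be summed, with errors adding. Changing either measure by $\eps$ in total variation changes the error by at most $\eps$. If $\nu$ is the exit law, from an open subset of $K$, of Brownian motion started with law $\mu$, then $\mu\prec\nu$ with no error.

\subsection{Separation functions}
The next notion lets us treat functions and maps together.
\begin{dfn}\label{dfn:sep}
A \emph{separation function} on $K$ is a function
\[
\Theta(p,q)=D^{-1}\max\bigl(\dist(f(p),f(q))-c,\,0\bigr),
\]
where $f:K\to\HH^m$ is continuous and is harmonic in the interior of $K$, where $D>0$ and $D\geq\diam f(K)$, and where either
\begin{enumerate}
\item[(a)] $m=1$ and $c=0$, or
\item[(b)] $\dist(f(p),f(p'))\leq c/2$ whenever $\dist_K(p,p')\leq2$.
\end{enumerate}
\end{dfn}
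Here $\HH^1=\RR$. Separation functions take values in $[0,1]$, and they restrict to separation functions on compact subsets.

\begin{lm}\label{lm:coupling}
Let $\mu,\nu$ be probability measures with $\delta_p\prec\mu$ and $\delta_q\prec\nu$ in $K$ up to $\eps$. Suppose that $\dist_K(p,\cdot)\leq2$ on $\supp\mu$. Then
\[
\Theta(p,q)\leq\int\Theta\,d\Pi+2\eps
\]
for every separation function $\Theta$ on $K$ and every coupling $\Pi$ of $\mu$ and $\nu$.
\end{lm}
\begin{proof}
In case (a), test the two relations on $\pm f/D$, after subtracting a constant.

In case (b) we may assume that $\dist(f(p),f(q))>c$. Consider the hyperplane orthogonal to $[f(p),f(q)]$ at distance $c/2$ from $f(p)$. Let $d_1$ be the distance to the closed half-space containing $f(q)$, and $d_2$ the distance to the opposite one. These functions are convex and $1$-Lipschitz, so $d_i\circ f$ is subharmonic and has oscillation at most $D$. Hence
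\[
\dist(f(p),f(q))=d_1(f(p))+d_2(f(q))\leq\int d_1\circ f\,d\mu+\int d_2\circ f\,d\nu+2D\eps.
\]
Let $p'\in\supp\mu$ and $q'\in K$. By (b), we have $d_2(f(p'))=0$ and $d_1(f(p'))\leq c$. If $d_2(f(q'))>0$, then $[f(p'),f(q')]$ meets the hyperplane, so its length is at least $d_1(f(p'))+d_2(f(q'))$. In all cases, therefore,
\[
d_1(f(p'))+d_2(f(q'))-c\leq D\Theta(p',q').
\]
Integrating against $\Pi$ finishes the proof.
\end{proof}

\subsection{Blocks and fronts}
Call a smooth function $\varphi$ on an open set $U\subseteq\HH^2$ \emph{admissible} if $\Hess\varphi\geq\varphi\,g_{\HH^2}$. We use three standard descriptions.
\begin{enumerate}
\item[(F)] In Fermi coordinates, with metric $dx^2+\cosh^2x\,dt^2$, the function $G(t)\cosh x$ is admissible if $G''\geq G$.
\item[(P)] In polar coordinates, with metric $dx^2+\sinh^2x\,dt^2$, the function $G(t)\sinh x$ is admissible if $G''\geq-G$.
\item[(K)] In Fermi coordinates, $z=(\tanh t,\tanh x/\cosh t)$ is the corresponding point of the Klein disc. The function $W(z)\cosh x\cosh t$ is admissible if $W$ is convex.
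\end{enumerate}

A \emph{block} in a complete Riemannian $3$-manifold is an open subset identified with $U\times J$, where $J$ is an open interval, on which the metric is
\[
g_{\HH^2}+\varphi^2dy^2.
\]
Here $\varphi>0$ is smooth on $U\times J$ and each $\varphi(\cdot,y)$ is admissible.

Blocks have $\Sec\leq-1$, by the computation for warped products in \cite{bo}. Indeed, the sheets $U\times\{y\}$ are totally geodesic. By the Gauss and Codazzi equations, their tangent planes are eigendirections of the curvature operator, with curvature $-1$. On the complementary planes $X\wedge\partial_y$, with $|X|=1$, the curvature is $-\Hess\varphi(X,X)/\varphi$. Derivatives in $y$ do not appear, so $\varphi$ may depend on $y$ in any smooth way.

A closed half-plane $H\subseteq U$ is \emph{tame} if, for every compact $J'\subset J$, the set $H\times J'$ is closed in the manifold and $\varphi\approx\cosh\dist(\cdot,b)$ on it. Here $b\in\HH^2$ is any fixed point.

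\begin{dfn}
A \emph{front} is a block together with a tame half-plane $H$ and Fermi coordinates in which $H=\{t\geq0\}$. Its \emph{face} is $\{t=0\}$, its \emph{axis} is $\{x=t=0\}$, and its \emph{future} is $\{t>0\}$. The front is \emph{standard} if $\varphi=G(t)\cosh x$ for all small $|t|$, for some function $G$.

A compact subset $K$ of the block has \emph{radius at most $R$} if each of its points is joined to the axis by a path in $K$ of length at most $R$.
\end{dfn}

For a density $\rho(x,y)$, we write $\rho|_T$ for the measure $\rho\,dx\,dy$ on $\{t=T\}$. A \emph{balanced pair} is a pair of compactly supported probability densities on a face with the same $y$-marginal.

A \emph{modification in} an open set $\Omega$ replaces the metric by a smooth complete one that has $\Sec\leq-1$ on $\Omega$. The new metric must agree with the old one outside a closed subset of the manifold contained in $\Omega$.

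\begin{remark}\label{rem:local}
If $K\cap\Omega=\emptyset$, a modification in $\Omega$ affects neither the relation $\prec$ in $K$, nor $\dist_K$, nor the separation functions on $K$. Each new modification below avoids all the compact sets used before it. Constructions in disjoint blocks are independent of each other.
\end{remark}

\section{Transporting measures between fronts}\label{sec:transport}
\subsection{Raising the warping function}
Fix a smooth convex function $m:\RR\to\RR$ with $m(z)=1$ for $z\leq\frac12$ and $m(z)=z$ for $z\geq2$. For $a>0$, define the regularized maximum $\mathcal M(a,b)=a\,m(b/a)$. It is convex, homogeneous of degree one and non-decreasing in both variables. By Euler's identity, it takes a pair of admissible functions to an admissible function.

Let $E$ be a tame half-plane or a union of two. Let $J'\subset J$ be a compact interval, and choose a smooth compactly supported function $\lambda:J\to[0,1]$ that equals $1$ on $J'$. Let $\varphi_1$ be a continuous function on $E\times J$ that is smooth, and admissible on each sheet, wherever it is positive. Assume that $\varphi_1<\varphi/2$ on $\partial E\times\supp\lambda$. To \emph{raise $\varphi$ by $\varphi_1$} is to replace $\varphi$ on $E\times J$ by
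\[
(1-\lambda)\varphi+\lambda\,\mathcal M(\varphi,\varphi_1).
\]
The metric only increases, so this is a modification in the interior of $E\times J$. If $\varphi_1\lesssim\cosh\dist(\cdot,b)$, tame half-planes remain tame.

Below, $\varphi_1$ always contains a factor $c>0$. We choose it small enough for the condition on $\partial E$, independently of the large parameter $\kappa$.

\subsection{The transport estimate}
Consider a compact box $\cB=I\times[-\xi,T]\times J'$ with metric
\[
dx^2+N(x)^2(dt^2+w_\kappa^2dy^2).
\]
Here $w_\kappa=w$ for $t\leq0$, and $w_\kappa=\mathcal M(w,qe^{\kappa s(t)})$ for $t\geq0$. The functions $N(x)$, $w(x,t,y)$ and $q(x,t)$ are smooth and positive, with $q<w/2$ at $t=0$. The function $s$ is smooth, with $s(0)=0$ and $s'>0$. None of them depends on $\kappa$.

\begin{lm}\label{lm:transport}
Let $\rho\geq0$ be integrable, with compact support in the interior of $I\times J'$. Then $\rho|_0\prec\rho|_T$ in $\cB$, up to an error that tends to zero as $\kappa\to\infty$.
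\end{lm}
\begin{proof}
By approximation we may assume that $\rho$ is smooth. A subharmonic function is bounded above by the harmonic function with the same boundary values, and $\rho|_T$ lives on the boundary. So it suffices to compare the two integrals of a harmonic function $h$ with $|h|\leq1$. After approximating its boundary values, we may assume that $h$ is smooth up to the open face $\{t=T\}$.

The equation for $h$ is
\[
\cD h:=\partial_t(w_\kappa h_t)+\partial_x(N^2w_\kappa h_x)+\partial_y(w_\kappa^{-1}h_y)=0.
\]
The function $z\mapsto\log m(e^z)$ has bounded derivatives of every positive order. Hence the first and second derivatives of $\log w_\kappa$ in $x$ and $y$ are bounded independently of $\kappa$. Also $w_\kappa\approx e^{\kappa s(t)}$ for $t\geq0$. It follows that
\begin{equation}\label{eq:V}
V=\int_{\max(t,0)}^T\frac{dt'}{w_\kappa(x,t',y)}
\quad\text{satisfies}\quad
|\partial_x^i\partial_y^jV|\lesssim\frac1{\kappa w_\kappa}\quad(i+j\leq2).
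\end{equation}
Let $\chi(t)$ be a cutoff that vanishes near $-\xi$ and equals $1$ for $t\geq-\xi/2$. Put $\sigma=\chi\rho V$. Then $w_\kappa\sigma_t=-\rho$ for $t>0$, and $w_\kappa\sigma_t=w\chi'\rho V$ for $t<0$. By \eqref{eq:V},
\begin{equation}\label{eq:sigma}
\cD\sigma=-\rho|_0+O(1/\kappa).
\end{equation}
Since $\sigma$ vanishes at $t=T$, Green's formula gives
\[
\int_\cB h\,\cD\sigma=-\int h\,d(\rho|_T).
\]
Together with \eqref{eq:sigma}, this proves the lemma.
\end{proof}
The reduction to harmonic functions in this proof will be used again without comment.

\subsection{Advancing and pivoting}
For the rest of this section and for \S\ref{sec:moves}, fix a front $\cF$, a compact interval $J'\subset J$, and $L,\eps>0$. All given densities have compact support in $|x|<L$ and in the interior of $J'$. Put
\[
\cB_T=[-L,L]\times[-\xi,T]\times J',
\]
where $\xi\in(0,T)$ is as small as we like. This box has radius at most $L+T$. We write $\cF_T$ for the front with half-plane $\{t\geq T\}$ over the interior of $J'$. Its future is disjoint from $\cB_T$.

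\begin{lm}\label{lm:advance}
Given $T>0$ and finitely many densities $\rho$, there is a modification in the future of $\cF$ after which $\cF_T$ is a standard front and $\rho|_0\prec\rho|_T$ in $\cB_T$ up to $\eps$.
\end{lm}
\begin{proof}
Raise $\varphi$ by $cG(t)\cosh x$. Here $G''\geq G$ everywhere, $G=e^{\kappa t}$ for $t\leq T+1$, and $G''=G$ for large $t$. The last condition preserves tameness. Since $H$ was tame, for large $\kappa$ the new function equals $cG(t)\cosh x$ when $t$ is near $T$ and $y\in J'$. Now apply Lemma \ref{lm:transport}.
\end{proof}

Next let $H,H'$ be tame half-planes of a block whose boundaries cross. Choose polar coordinates $(x,t)$ at the crossing point such that $H=\{0\leq t\leq\pi\}$ and $H'=\{T\leq t\leq T+\pi\}$, where $0<T<\pi$.

\begin{lm}\label{lm:pivot}
Given finitely many densities $\rho$ supported in $0<x<L$, there is a modification in the interior of $(H\cup H')\times J$ after which $\rho|_0\prec\rho|_T$ up to $\eps$ in the sector
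\[
\{0\leq x\leq L,\ -\xi\leq t\leq T\}\times J'.
\]
The block remains a block, and its tame half-planes remain tame.
\end{lm}
\begin{proof}
Let $G=e^{\kappa t}$ on $[0,T]$. Continue it smoothly to $[0,T+\pi]$ so that $G''+G$ is non-negative, and vanishes from shortly after $T$ onwards. If it vanishes soon enough, then
\[
G(T+\pi)=-G(T)+\int_T^{T+\pi}\sin(t-T)\,(G''+G)\,dt<0.
\]
Thus $cG(t)\sinh x<\varphi/2$ on the boundary of $H\cup H'$, including the vertex. Raise $\varphi$ by this function, and apply Lemma \ref{lm:transport} with $N=\sinh x$.
\end{proof}
We call this \emph{pivoting from $H$ to $H'$}. It preserves both $y$ and the distance from the vertex.

\section{Splitting, diffusing and folding}\label{sec:moves}
In this section $\gamma(y)$ denotes a probability density, and $(\alpha\otimes\gamma)(x,y)=\alpha(x)\gamma(y)$.

\subsection{Splitting a measure among the sheets}
\begin{lm}\label{lm:split}
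Let $\alpha(x),\beta(x)$ be probability densities with $\alpha\beta=0$. Write them as finite convex combinations of probability densities with the same positive weights,
\[
\alpha=\sum_im_i\alpha_i,\qquad\beta=\sum_im_i\beta_i.
\]
Given $T>0$, there is a modification in the future of $\cF$ after which $\cF_T$ is a front and, in $\cB_T$ up to $\eps$,
\[
(\alpha\otimes\gamma)|_0\prec\sum_im_i(\alpha_i\otimes\gamma_i)|_T,\qquad
(\beta\otimes\gamma)|_0\prec\sum_im_i(\beta_i\otimes\gamma_i)|_T.
\]
Here the $\gamma_i$ are probability densities with disjoint compact supports contained in $\supp\gamma$.
\end{lm}
\begin{proof}
Divide the circle $\RR/\mathbb Z$, with coordinate $\theta$, into arcs of lengths $m_i$. On the $i$-th arc put $a_*(x,\theta)=(\alpha_i+\beta_i)/(\alpha+\beta)$, with $a_*=1$ where $\alpha+\beta=0$. Then $a_*$ has mean one in $\theta$. On the $i$-th arc we have $a_*\alpha=\alpha_i$ and $a_*\beta=\beta_i$.

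By mollifying, choose a smooth positive function $a(x,t,\theta)$ with mean one in $\theta$, such that $a-1$ has compact support in $\{t>T/2\}$ and $a(\cdot,T,\cdot)$ is close to $a_*$ in $L^1((\alpha+\beta)\,dx\,d\theta)$.

In the Klein coordinates of (K), choose $C$ so large that $\Psi=Cz_2^2+\log a$ satisfies $\partial_{z_2}^2\Psi\geq1$ on the closed disc. Then $W=e^{\kappa z_1+\Psi}$ is convex in $z$ for large $\kappa$. Indeed,
\[
W^{-1}\Hess W=\Hess\Psi+(\kappa\,dz_1+d\Psi)^2.
\]
The first term is positive on directions near $\pm\partial_{z_2}$, and the second dominates on the remaining directions.

Raise $\varphi$ by $cW(z,y/\omega)\cosh x\cosh t$, where $\omega>0$ is small. For large $\kappa$, the regularized maximum equals its second argument on $\cB_T\cap\{t\geq T/4\}$. Hence on $\cB_T$ the new coefficient is $w_\kappa\,a(x,t,y/\omega)$, where $w_\kappa$ is as in Lemma \ref{lm:transport} with $s=\tanh t$. It is independent of $y$ for $t\geq T/4$. Let $\cD_\omega$ be the operator $\cD$ with $w_\kappa a$ in place of $w_\kappa$.

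Let $\rho$ be a smooth approximation to $\alpha\otimes\gamma$ or to $\beta\otimes\gamma$. Fix a large $\kappa$, and let $\sigma$ be the function in \eqref{eq:sigma}. We correct $\sigma$ by a two-scale expansion, as in periodic homogenization \cite{blp}. Let $A$ be the mean-zero solution of $A_\theta=a-1$, and put
\[
S=\partial_t\bigl(w_\kappa(a-1)\sigma_t\bigr)+\partial_x\bigl(N^2w_\kappa(a-1)\sigma_x\bigr)+w_\kappa^{-1}\partial_\theta(a^{-1}A\sigma_{yy}).
\]
Since $S$ has mean zero in $\theta$, the equation $\partial_\theta(a^{-1}B_\theta)=-w_\kappa S$ has a unique periodic solution $B$ of mean zero. The functions $A$, $S$ and $B$ vanish for $t\leq T/2$. Let $\zeta(t)$ be a cutoff that vanishes near $T$ and equals $1$ outside a slightly larger neighborhood of $T$. Evaluating at $\theta=y/\omega$, set
\[
\sigma_\omega=\sigma+\omega A\sigma_y+\omega^2\zeta B.
\]
The total $y$-derivative of $\sigma_\omega$ is $a\sigma_y+\omega(A\sigma_{yy}+\zeta B_\theta)+\omega^2\zeta B_y$. Therefore
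\[
\cD_\omega\sigma_\omega=\cD\sigma+(1-\zeta)S+O(\omega).
\]
At $t=T$ we have $\sigma_\omega=0$ and $w_\kappa a\,\partial_t\sigma_\omega=-a\rho+O(\omega)$. Choose $\zeta$ so that $(1-\zeta)S$ has small integral for all $\omega$, and then take $\omega$ small. Green's formula shows that $\rho|_0\prec(a\rho)|_T$, with an error as small as we wish.

Finally, let $\gamma_i$ be the normalized restriction of $\gamma$ to the set where $y/\omega$ lies in a slightly shortened closed $i$-th arc. For small $\omega$, the densities $a\,(\alpha\otimes\gamma)$ and $a\,(\beta\otimes\gamma)$ at $t=T$ are close in $L^1$ to the required sums.
\end{proof}

\subsection{Diffusing along a line}
Let $x_s$ be the diffusion on $(-L,L)$ with generator $\mathcal L=\partial_x(\cosh^2x\,\partial_x)$, killed at the endpoints. Given an independent random time $\vartheta>0$, let $Q_x$ be the density of $x_\vartheta$ when $x_0=x$. Put $Q\alpha=\int Q_x\,\alpha(x)\,dx$. The map $x\mapsto Q_x$ is continuous into $L^1$.

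\begin{lm}\label{lm:heat}
For each $\delta\in(0,1)$ there is a random time $\vartheta>0$, with
\begin{equation}\label{eq:clock}
\mathbb E\vartheta\leq8\delta^2,\qquad\mathbb P(\vartheta\geq\delta^2/16)\geq\tfrac12,
\end{equation}
for which the following holds. Given $\cF$, $J'$, $L$, $\eps$, $\gamma$ and finitely many probability densities $\alpha(x)$, there is a modification in the future of $\cF$ after which $\cF_{4\delta}$ is a front and
\[
(\alpha\otimes\gamma)|_0\prec(Q\alpha\otimes\gamma)|_{4\delta}
\]
in $\cB_{4\delta}$ up to $\eps+1-\|Q\alpha\|_1$.
\end{lm}
\begin{proof}
For each large $\kappa$, fix a function $G$ with $G''\geq G$, such that $G=e^{\kappa t}$ for $t\leq\delta$ and $G''=G$ for $t\geq3\delta/2$. Then $G'>0$, and on $[2\delta,4\delta]$ we have
\[
G'/G\leq\coth(t-3\delta/2)\leq3/\delta.
\]
Let $t_s$ be the diffusion with generator $\partial_t^2+(G'/G)\partial_t$, started at $\delta$ and independent of $x_s$. Let $\vartheta_\kappa$ be its exit time from $(\delta/2,4\delta)$.

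The scale function $\int dt/G$ shows that the exit occurs at $4\delta$ with probability tending to one as $\kappa\to\infty$. Dynkin's formula for $(t-\delta/2)^2$ gives $\mathbb E\vartheta_\kappa\leq8\delta^2$. Before exiting at $4\delta$, the process must reach $3\delta$ and then leave $(2\delta,4\delta)$. For $s\leq1/6$, the drift bound and Doob's inequality show that this last passage takes time less than $s\delta^2$ with probability at most $8s$. Hence a subsequence of the $\vartheta_\kappa$ converges in law to a positive random variable $\vartheta$ satisfying \eqref{eq:clock}. This choice depends only on $\delta$.

Raise $\varphi$ by $cG(t)\cosh x$. Lemma \ref{lm:transport} carries the measures to $t=\delta$. We may assume that $\gamma$ is smooth. Let $h$ be harmonic in $\cB_{4\delta}$ with $|h|\leq1$, and put $\bar h=\int h\gamma\,dy$. For large $\kappa$ and $t\geq\delta/2$,
\[
\Bigl|\bar h_{tt}+\frac{G'}G\bar h_t+\mathcal L\bar h\Bigr|\leq\frac{\|\gamma''\|_1}{c^2G^2}\lesssim e^{-\kappa\delta}.
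\]
Apply Dynkin's formula to $\bar h(x_s,t_s)$, where $x_0$ has law $\alpha$, stopping at $\vartheta_\kappa$ or when $x_s$ is killed. The law of $x_s$ depends continuously on $s$ in $L^1$. So along the subsequence, the surviving mass on $t=4\delta$ converges to $Q\alpha$ in $L^1$. The remaining mass tends to $1-\|Q\alpha\|_1$.
\end{proof}

\subsection{Folding}
For a density $\alpha$ on $(0,\infty)$, put $\alpha^\ev(x)=\frac12\alpha(|x|)$.

\begin{lm}\label{lm:fold}
Suppose we are given finitely many smooth balanced pairs $(\alpha,\beta)$ supported in $0<x<L$. After a modification in the future of $\cF$, there are a compact set $K$ of radius at most $L+\eps$ and finitely many fronts $\cF_j$, points $y_j\in J'$ and probability densities $\gamma_j$ with the following properties.
\begin{enumerate}
\item The blocks of the $\cF_j$ are disjoint and lie in the future of $\cF$. Their futures are disjoint from $K$.
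\item Every point of the axis of $\cF_j$ is joined in $K$ to the point $y_j$ of the axis of $\cF$ by a path of length at most $\eps$.
\item For each given pair there are weights $m_j\geq0$ with sum one such that, in $K$ up to $\eps$,
\[
\alpha|_0\prec\sum_jm_j\,\alpha_j^\ev\otimes\gamma_j,\qquad
\beta|_0\prec\sum_jm_j\,\beta_j^\ev\otimes\gamma_j.
\]
The $j$-th terms lie on the face of $\cF_j$. When $m_j>0$, the probability densities $\alpha_j$ and $\beta_j$ are multiples of $\alpha(\cdot,y_j)$ and $\beta(\cdot,y_j)$.
\end{enumerate}
\end{lm}
\begin{proof}
It suffices to take $\eps$ small and to obtain errors bounded by an absolute multiple of $\eps$.

\emph{The new sheets.} Raise $\varphi$ by $ce^{\kappa t}\cosh x$. By tameness, the new function equals $ce^{\kappa t}\cosh x$ on all of $\{t\geq C/\kappa\}\times J'$, for a fixed $C$. There, in the coordinate $v=e^{-\kappa t}/(c\kappa)$, the metric is
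\[
dx^2+\cosh^2x\,\frac{dv^2+dy^2}{\kappa^2v^2}.
\]
The old sheets correspond to vertical lines in the $(y,v)$ half-plane. We replace them by semicircles.

Put $d=\kappa^{-2}$ and $y_j=2jd$, using those $j$ for which $[y_j-d,y_j+d]\subset J'$. For large $\kappa$, the disjoint open half-discs of radius $d$ centered at the $y_j$ lie in the region just described. In the $j$-th half-disc write
\[
y=y_j+y'\tanh\kappa\tau,\qquad v=y'/\cosh\kappa\tau,\qquad0<y'<d.
\]
The metric becomes
\begin{equation}\label{eq:newblock}
dx^2+\cosh^2x\,d\tau^2+\Bigl(\frac{\cosh x\cosh\kappa\tau}{\kappa y'}\Bigr)^2dy'^2.
\end{equation}
This is a block whose sheets are whole hyperbolic planes. We use its part over $J_j=(2\eps d,(1-\eps)d)$.

\emph{Entering the new blocks.} Let $Z$ be a smooth positive $2$-periodic function with $Z(s)=|s|$ for $\eps\leq|s|\leq1-\eps$. Put $v_1(y)=\kappa^{-3}d\,Z(y/d)$, so that $\|v_1\|_{C^2}=O(1/\kappa)$. The surface $v=v_1(y)$ is a graph $t=T(y)$, with $T(y)=O(\kappa^{-1}\log\kappa)$. Let
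\[
K_0=\{0\leq x\leq L,\ -\xi\leq t\leq T(y),\ y\in J'\}.
\]
Define $V$ as in \eqref{eq:V}, but with upper limit $\infty$. The same estimates hold, and $V=v$ for $t\geq C/\kappa$. If $\rho$ is one of the given densities, put
\[
\sigma=\chi\rho\,(V-v_1).
\]
On $K_0$ we have $w_\kappa v_1\leq w_\kappa V\lesssim1/\kappa$. Together with the $C^2$ bound on $v_1$, this shows that \eqref{eq:sigma} still holds. The function $\sigma$ vanishes on the graph, where its flux is
\[
w_\kappa\sigma_t-T'w_\kappa^{-1}\sigma_y=-\rho\,(1+v_1'^2).
\]
So $\rho|_0$ is swept in $K_0$, up to $o(1)$, to the measure $\rho\,dx\,dy$ on the graph.

Define $\tau_0$ by $\sinh\kappa\tau_0=\kappa^3$, so that $\tau_0\to0$. In the $j$-th block over $J_j$, the set $K_0$ is $\{0\leq x\leq L,\ |\tau|\leq\tau_0\}$, and the graph consists of the two faces $\tau=\pm\tau_0$. Up to a total error $O(\eps)+o(1)$, the swept measure is the sum over $j$ of the measures $\rho(x,y_j)\,dx\,dy'$ on both faces.

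\emph{Restoring tameness.} Choose $G$ with $G''\geq G$ such that $G=\cosh\kappa\tau$ for $|\tau|\leq1$ and $G''=G$ for $|\tau|\geq2$. In \eqref{eq:newblock}, replace $\cosh\kappa\tau$ by $G(\tau)$ over most of $J_j$, interpolating with a cutoff in $y'$.

This does not affect $K_0$, and the metric remains complete. Indeed, it dominates a product metric on the block and is unchanged near the ends of $J_j$. A path of finite length therefore eventually stays either outside the altered set or in a complete closed slab. Shrink $J_j$ slightly so that the cutoff equals one on it. Every half-plane of the block is now tame.

\emph{Opening the fold.} In the $j$-th block, pivot from $\{\tau\geq\tau_0\}$ to $\{x\leq0\}$. Then pivot from $\{\tau\leq-\tau_0\}$ to $\{x\leq0\}$. Both angles are $\pi/2$. For small $\xi$, the two sectors of Lemma \ref{lm:pivot} lie in $\{x\geq0,\tau>0\}$ and $\{x\geq0,\tau<0\}$. So neither pivot affects $K_0$, and the second does not affect the first sector.

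The two pivots take the points $(x,\pm\tau_0)$ to $(0,\pm(\tau_0+x))$. Hence the measures arrive on the geodesic $\{x=0\}$. Since $\tau_0\to0$, their densities there are $\rho(|\tau|,y_j)\,d\tau\,dy'$, up to a total error $o(1)$.

Let $\cF_j$ be the front with half-plane $\{x\leq0\}$ and axis $\{x=\tau=0\}$. Let $K$ be the union of $K_0$ and the sectors, and let $\gamma_j$ be uniform on a compact interval filling most of $J_j$. For each pair, take $m_j$ proportional to the common $y$-marginal at $y_j$. This gives (1) and (3). The axis of $\cF_j$ lies on the segment $\{x=0,\ y=y_j,\ 0\leq t\leq T(y_j)\}$ of $K_0$, whose length tends to zero. This gives (2). The radius bound follows since $T(y)$ and $\tau_0$ tend to zero.
\end{proof}

\section{Merging two measures on a front}\label{sec:merge}
\subsection{The cost of merging}
Let $n\geq0$ and $\eta>0$. An \emph{$(n,\eta)$-pair over $J'$} consists of points $p=(x,0,y)$ and $q=(x',0,y)$ on the face of a front, with
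\[
|x|\leq\eta,\qquad|x'-n|\leq\eta,\qquad y\in J'.
\]

\begin{dfn}
For $R\in\RR$, let $\Phi_\eta(n,R)$ be the infimum of the numbers $d\leq1$ with the following property. For every standard front and every compact $J'\subset J$, there are a modification in its future and a compact set $K$ of radius at most $R-\eta$ such that $K$ contains all $(n,\eta)$-pairs over $J'$ and
\[
\Theta(p,q)\leq d
\]
for all these pairs and all separation functions $\Theta$ on $K$. If there is no such $d$, put $\Phi_\eta(n,R)=1$.
\end{dfn}

If $|n-n'|\leq\eta'$ and $|R-R'|\leq\eta'$, then
\begin{equation}\label{eq:usc}
\Phi_\eta(n',R')\leq\Phi_{\eta+\eta'}(n,R).
\end{equation}
So $\Phi=\lim_{\eta\to0}\Phi_\eta$ exists and is upper semicontinuous. We first use it to control densities.

\begin{lm}\label{lm:densities}
Let $\alpha,\beta$ be probability densities with compact support in $(-L,L)$ and $\alpha\beta=0$, and let $\pi$ be a coupling of them. Let $R\geq L$ and $\eps>0$. Given a front and a compactly supported probability density $\gamma$, there are a modification in its future, a compact set $K$ of radius at most $R+\eps$, and a coupling $\Pi$ of probability measures $\mu,\nu$ such that
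\begin{enumerate}
\item $(\alpha\otimes\gamma)|_0\prec\mu$ and $(\beta\otimes\gamma)|_0\prec\nu$ in $K$ up to $\eps$;
\item $\supp\mu$ is within $\dist_K$-distance $\eps$ of the support of $(\alpha\otimes\gamma)|_0$;
\item every separation function on $K$ satisfies
\[
\int\Theta\,d\Pi\leq\int\Phi(|b-a|,R-|a|)\,d\pi(a,b)+\eps.
\]
\end{enumerate}
\end{lm}
\begin{proof}
Partition $(-L,L)$ into intervals $I_i$ of length at most $\eta$, and pick points $a_i\in I_i$. Let $\alpha_i,\beta_i$ be the normalized restrictions of $\alpha,\beta$ to $I_i$, and put $m_{ij}=\pi(I_i\times I_j)$. Omitting zero terms,
\[
\alpha=\sum m_{ij}\alpha_i,\qquad\beta=\sum m_{ij}\beta_j.
\]
Apply Lemma \ref{lm:split} and then Lemma \ref{lm:advance}, advancing by a total of $T\leq\eps/\cosh L$. We obtain measures
\[
\mu=\sum m_{ij}\,\alpha_i\otimes\gamma_{ij},\qquad\nu=\sum m_{ij}\,\beta_j\otimes\gamma_{ij}
\]
on a standard front, and they satisfy (1) and (2). Let $\Pi$ couple corresponding terms, with equal $y$-coordinates.

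Cover the supports of the $\gamma_{ij}$ by finitely many disjoint open intervals, each meeting only one support. Over an interval belonging to $(i,j)$, move the origin of $x$ to $a_i$, and reverse $x$ if necessary. The coupled points are then $(|a_j-a_i|,\eta)$-pairs. The new axis is within distance $T+|a_i|$ of the original one.

In each of these disjoint blocks apply the definition of $\Phi_\eta(|a_j-a_i|,R-|a_i|)$, doing nothing if this number is $1$. The union $K$ of all the sets used has radius at most $R+\eps$, and we can arrange that
\[
\int\Theta\,d\Pi\leq\sum m_{ij}\Phi_\eta(|a_j-a_i|,R-|a_i|)+\eps/2.
\]
By \eqref{eq:usc} and the reverse Fatou lemma, this gives (3) for small $\eta$.
\end{proof}

\subsection{One cycle}
Fix $n\geq0$, and use the kernel $Q$ of Lemma \ref{lm:heat} with $L=n+1$. Put $\ell=\min(n,1)/2$ if $n>0$, and $\ell=1/2$ if $n=0$. Let $\alpha_\delta$ be the normalized restriction of $Q_0$ to $(0,\ell)$. For $n>0$, let $\beta_\delta$ be the normalized restriction of $Q_n$ to $(n-\ell,n+\ell)$. For $n=0$, put $\beta_\delta=\alpha_\delta$.

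Apply Dynkin's formula to $x-x_0$ and $(x-x_0)^2$, stopping when $|x_s-x_0|=\ell$. Since $\mathbb E\vartheta\leq8\delta^2$, we obtain, with constants depending on $n$,
\begin{equation}\label{eq:tails}
\|Q_0-\alpha_\delta^\ev\|_1+\bigl\|\tfrac12(Q_n+Q_{-n})-\beta_\delta^\ev\bigr\|_1=O(\delta^2).
\end{equation}
For $n>0$, let $a,b$ be independent with densities $\alpha_\delta,\beta_\delta$. The same calculation gives
\begin{equation}\label{eq:moments}
|\mathbb E(b-n)|+\mathbb E(b-n)^2+\mathbb Ea^2=O(\delta^2).
\end{equation}
By \eqref{eq:clock}, we have $\delta^2/16\leq\vartheta\leq32\delta^2$ with probability at least $1/4$. When $x_0=0$, the mean of $|x_s|\mathbf 1_{|x_s|<\ell}$ is asymptotic to $2\sqrt{s/\pi}$ as $s\to0$. Hence, for small $\delta$,
\begin{equation}\label{eq:gain}
\mathbb Ea\geq\delta/16.
\end{equation}

\begin{lm}\label{lm:cycle}
Let $R\geq n+3$. If $n=0$, then $\Phi(n,R)=0$. If $n>0$, then as $\delta\to0$,
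\[
\Phi(n,R)\leq\mathbb E\,\Phi(b-a,\,R-6\delta-a)+O(\delta^2).
\]
\end{lm}
\begin{proof}
Fix a small $\delta<1/10$, and let $\eps<\delta/10$. Choose $\eta<\delta/10$ so small that $\|Q_x-Q_{x'}\|_1\leq\eps$ whenever $x\in\{0,\pm n\}$ and $|x-x'|\leq6\eta$. Let a standard front and a compact $J'\subset J$ be given.

\emph{From points to balanced pairs.} Near the face, the Laplacian is
\[
\partial_x^2+2\tanh x\,\partial_x+\cosh^{-2}x\,\Delta_S,
\]
where $\Delta_S$ is the Laplacian of $dt^2+G(t)^2dy^2$. So the $(t,y)$-component of Brownian motion is a time change of Brownian motion on this surface. In particular, its hitting laws do not depend on $x$.

Choose $t_0\in(0,\eta)$ very small. Then Brownian motion from either point of an $(n,\eta)$-pair over $J'$ hits $\{t=t_0\}$ before leaving a small neighborhood of that point, with probability at least $1-\eps$. The $y$-marginals of the two resulting measures differ by at most $2\eps$. Trim the measures to a common marginal, normalize them and mollify them. We obtain a smooth balanced pair $(\alpha,\beta)$ with
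\[
\delta_p\prec\alpha|_{t_0},\qquad\delta_q\prec\beta|_{t_0}
\]
up to $O(\eps)$, supported within distance $\eta$ of $p$ and $q$ respectively. All this takes place in a thin box $K_1\subset\{t\leq t_0\}$ of radius at most $n+2$, whose interior contains all the pairs.

By Cheng's gradient estimate \cite{cheng}, a harmonic map from $K_1$ to $\HH^m$ with image of diameter at most $D$ has gradient $\lesssim D$ near the pairs. The constant depends only on the metric on $K_1$, which will not change. So separation functions are equicontinuous on the set of pairs. At the cost of an error $\eps$, it suffices to treat finitely many pairs.

\emph{Folding and diffusing.} On the front $\{t\geq t_0\}$, move the origin to $x=-3\eta$. Then each $\alpha$ is supported in $0<x<6\eta$, and each $\beta$ in $n<x<n+6\eta$. Apply Lemma \ref{lm:fold}, and then Lemma \ref{lm:heat} on each of the fronts $\cF_j$. By \eqref{eq:tails} and the choice of $\eta$,
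\[
\delta_p\prec\sum_jm_j\,\alpha_\delta^\ev\otimes\gamma_j,\qquad
\delta_q\prec\sum_jm_j\,\beta_\delta^\ev\otimes\gamma_j
\]
up to $O(\eps+\delta^2)$. Only the weights $m_j$ depend on $(p,q)$. By parts (2) and (3) of Lemma \ref{lm:fold}, the first sum is supported within distance $\frac12+4\delta+\eps+7\eta<1$ of $p$, measured in the sets used so far.

If $n=0$, the two sums coincide. Lemma \ref{lm:coupling} with the diagonal coupling gives $\Phi(0,R)=O(\eps+\delta^2)$, and hence $\Phi(0,R)=0$.

\emph{Splitting.} Let $n>0$. Couple $\alpha_\delta^\ev$ and $\beta_\delta^\ev$ by the law of $\pm(a,b)$, with a single independent fair sign. On each of the last fronts apply Lemma \ref{lm:densities}, with this coupling and with $R-6\delta$ in place of $R$. Average the resulting couplings with the weights $m_j$. The first marginal is still supported within distance $2$ of $p$. So Lemma \ref{lm:coupling} gives
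\[
\Theta(p,q)\leq\mathbb E\,\Phi(b-a,R-6\delta-a)+O(\eps+\delta^2).
\]
Measured from the original axis, the sets from this last step lie within distance
\[
t_0+3\eta+\eps+4\delta+(R-6\delta+\eps)\leq R-\eta.
\]
The earlier sets lie within distance $n+2$. Letting $\eps\to0$ finishes the proof.
\end{proof}

\subsection{A maximum principle}
\begin{prop}\label{prop:zero}
If $R>200(n+1)$, then $\Phi(n,R)=0$.
\end{prop}
\begin{proof}
For $\lambda>0$, put
\[
B(n,R)=\exp\bigl(\lambda(n+1-R/200)\bigr).
\]
It suffices to show that $\Phi\leq B$ for every $\lambda$.

Suppose that $\Phi-B$ is positive somewhere in $\{R\leq R_1\}$. Since $\Phi\leq1$, it can only be positive where $R>200(n+1)$. By upper semicontinuity, it attains a positive maximum over $\{R\leq R_1\}$ at such a point $(n,R)$. By Lemma \ref{lm:cycle}, we have $n>0$ and
\[
B(n,R)\leq\mathbb E\,B(b-a,R-6\delta-a)+O(\delta^2).
\]
Divide by $B(n,R)$ and use \eqref{eq:moments} and \eqref{eq:gain}. This gives
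\begin{align*}
1&\leq\mathbb E\exp\Bigl(\lambda\Bigl(b-n-a+\frac{a+6\delta}{200}\Bigr)\Bigr)+O(\delta^2)\\
&\leq1-\frac{\lambda\delta}{200}\Bigl(\frac{199}{16}-6\Bigr)+O(\delta^2),
\end{align*}
which is false for small $\delta$.
\end{proof}

\begin{cor}\label{cor:merge}
Let $(\alpha,\beta)$ be a balanced pair on a front, supported in $|x|<L$ and with mutually singular $x$-marginals. For every $\eps>0$ there are a modification in the future, a compact set $K$ of radius at most $500(L+1)$, and a coupling $\Pi$ of probability measures $\mu,\nu$ such that
\begin{enumerate}
\item $\alpha|_0\prec\mu$ and $\beta|_0\prec\nu$ in $K$ up to $\eps$;
\item $\supp\mu$ is within $\dist_K$-distance $1$ of $\supp\alpha|_0$;
\item $\int\Theta\,d\Pi\leq\eps$ for every separation function $\Theta$ on $K$.
\end{enumerate}
\end{cor}
\begin{proof}
Average $\alpha$ and $\beta$ in $y$ over short intervals, and then shorten these intervals slightly. This approximates the pair in $L^1$ by a convex combination of pairs $(\alpha_i\otimes\gamma_i,\beta_i\otimes\gamma_i)$ that lie in disjoint blocks and satisfy $\alpha_i\beta_i=0$. The supports grow as little as we wish. Apply Lemma \ref{lm:densities} to each pair, with $R=450(L+1)$ and any coupling. The integrand in its third conclusion vanishes by Proposition \ref{prop:zero}.
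\end{proof}
Note that the radius in Corollary \ref{cor:merge} does not depend on $\eps$.

\section{Extending the metric beyond a large ball}\label{sec:extension}
We now create a block outside an arbitrary ball. Let $g=dr^2+g_r$ be a Hadamard metric on $\RR^3$, in polar coordinates around $o$. Write $B(R)$ for the closed ball of radius $R$ around $o$. Assume that $\Sec\leq-k(r)$ on $B(R+1)$.

Let $\hat g$ be any metric on $S^2$. Choose a smooth family $h_r$ of metrics on $S^2$ with $h_r=g_r$ for $r\leq R+\frac12$ and $h_r=\hat g$ for $r\geq R+1$. Given $\Lambda\geq\kappa>1$, put $r_0=R+1+1/\Lambda$. Choose a smooth non-decreasing function $P(r)$ with
\[
P=0\text{ on }[0,R],\qquad P=\kappa\text{ on }[R+1/\kappa,R+1],\qquad P=\Lambda\text{ on }[r_0,\infty).
\]
Put $F(r)=\exp\int_0^rP$ and $\tilde g=dr^2+F^2h_r$.

\begin{lm}\label{lm:extension}
For large $\kappa$ and all $\Lambda\geq\kappa$, the metric $\tilde g$ is Hadamard. It has $\Sec\leq-k(r)$ for $r\leq R+2$, and $\Sec\leq-\Lambda^2/2$ for $r\geq r_0$.

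If $\rho\geq0$ is an integrable density on $S^2$, then $\rho|_{r=R}\prec\rho|_{r=r_1}$ in $B(r_1)$ up to an error that tends to zero as $\kappa\to\infty$. The convergence is uniform in $\Lambda$ and in $r_1\in[R+1,R+2]$.
\end{lm}
\begin{proof}
Let $A=\frac12h_r^{-1}\partial_rh_r$, and let $K_h$ be the Gauss curvature of $h_r$. The spheres of $\tilde g$ have shape operator $A+P$. By the Riccati, Codazzi and Gauss equations, minus the curvature operator of $\tilde g$ is
\[
\mathcal N=\begin{pmatrix}
A'+A^2+2PA+P'+P^2& b/F\\
b^T/F&\det(A+P)-K_h/F^2
\end{pmatrix}.
\]
The first block corresponds to the radial planes, and the vector $b$ depends only on $h_r$.

Near $r=R$, let $\mathcal N_0\geq k(r)$ be the corresponding matrix for $g$. There $A$ is positive definite. With $E=\mathrm{diag}(1,1,F^{-1})$, the difference $(\mathcal N-k)-E(\mathcal N_0-k)E$ is block diagonal. Its first block is non-negative, and its last entry is
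\[
(1-F^{-2})(\det A-k)+P\operatorname{tr}A+P^2.
\]
Since $P$ is non-decreasing, $1-F^{-2}\leq2P(r)(r-R)$. So the last entry is non-negative on an interval $[R,R+\xi]$ that does not depend on $\kappa$. Hence $\mathcal N\geq k(r)$ on this interval.

On $[R+\xi,R+1]$ we have $\mathcal N=\kappa^2+O(\kappa)$. For $r\geq R+1$ we have $A=0$ and $b=0$, so $\mathcal N\geq P^2/2$ once $\kappa$ is large. This proves the curvature bounds. Completeness is clear.

For the last assertion, we may assume that $\rho$ is a smooth density with respect to the area form of $\hat g$. Let $j$ be the area density of $h_r$ with respect to $\hat g$. As in Lemma \ref{lm:transport}, put
\[
\sigma=\chi(r)\,\rho\int_{\max(r,R)}^{r_1}\frac{dr'}{F^2j},
\]
where the fixed cutoff $\chi$ vanishes near $0$ and equals $1$ for $r\geq R/2$. Since $\int_R^\infty F^{-2}\leq2/\kappa$,
\[
F^2j\,\Delta\sigma=\partial_r(F^2j\sigma_r)+j\Delta_{h_r}\sigma=-\rho|_{r=R}+O(1/\kappa).
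\]
Green's formula finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
\subsection{One stage of the construction}
\begin{prop}\label{prop:stage}
Let $g$ be a Hadamard metric on $\RR^3$ with $\Sec\leq-k(r)$ on $B(R+1)$. Let $p$ be an interior point of $B(R)$, and let $\eps>0$. There are $R'\geq R+1$ and a Hadamard metric $g'$, equal to $g$ on $B(R)$, with the following properties. All balls and distances refer to $g'$.
\begin{enumerate}
\item We have $\Sec\leq-k(r)$ on $B(R'+1)$.
\item If $h$ is harmonic on $B(R')$ and $|h|\leq\psi(r)$, then $|h(p)-h(o)|\leq\eps$.
\item If $f:B(R')\to\HH^m$ is harmonic and satisfies \eqref{eq:coarse}, then $\diam f(B(R))\leq34L_f$.
\end{enumerate}
\end{prop}
\begin{proof}
We choose a first tolerance $\eps_1$, then $R'$, then $\Lambda$, and finally a second tolerance $\eps_2$. Errors of size $\eps_1$ will occur only inside $B(R+2)$. Take $\eps_1$ much smaller than both $1$ and $\eps/\psi(R+2)$.

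\emph{Step 1: coordinates on the sphere.} Let $\omega_p,\omega_o$ be the harmonic measures on $\partial B(R)$ seen from $p$ and $o$. Identify the sphere minus a point with $\RR^2$. Approximate $\omega_p-\omega_o$ by a step function of integral zero on a fine grid, whose values are integer multiples of one small number.

Cut the squares of the grid into strips of equal absolute mass, and shrink the strips slightly, keeping their masses. We obtain a measure $\omega$ within $\eps_1$ of $\omega_p-\omega_o$ in total variation. It is uniform on each of finitely many small disjoint closed rectangles. Choose points $z_0,\dots,z_N$ outside the rectangles that are $1$-dense in $\partial B(R)$.

There is a diffeomorphism of $\RR^2$ that takes the rectangles affinely to squares $[2i,2i+1]\times[0,1]$ and takes the points $z_i$ to the line $\RR\times\{-1\}$. To construct it, shrink the rectangles, move them and the points by an isotopy, and expand the rectangles again. We place $z_0$ to the right of all the squares and all the other points. In the new coordinates $(s,y)$,
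\[
\omega=\rho_0(s)\mathbf 1_{[0,1]}(y)\,ds\,dy,\qquad\int\rho_0=0.
\]
Choose $\hat g$ equal to $ds^2+dy^2$ on a bounded open square $\Sigma$ that contains all these squares and points. Fix $\kappa$ as in Lemma \ref{lm:extension}, so large that the positive and negative parts of $\omega$ are transported with error at most $\eps_1$.

\emph{Step 2: a polygon.} In the upper half-plane, with coordinates $(s,v)$, consider the half-planes
\[
H_j=\{(s-j)^2+v^2\leq1\},\qquad j\in\mathbb Z.
\]
Consecutive ones overlap, and the others are disjoint. The boundary $\Gamma$ of their union is an infinite polygon. Its $j$-th side is the arc of $\partial H_j$ with $|s-j|\leq\frac12$, which has length $\log3<2$.

Brownian motion in $\HH^3=\{(s,v,y):v>0\}$ started at height $v=2$ hits $\Gamma\times\RR$ almost surely. By periodicity, there is a number $\ell$ such that it does so before leaving the ball of radius $\ell$ around its starting point, with probability at least $1-\eps_1$.

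Put $r_1=r_0+(\ell+1)/\Lambda$ and $v=2e^{-\Lambda(r-r_1)}$, and multiply the coordinates $s,y$ by $2\Lambda F(r_1)$. On $\{r>r_0\}\times\Sigma$ we then have
\[
\Lambda^2\tilde g=\frac{ds^2+dv^2+dy^2}{v^2}.
\]
For the metric $\Lambda^2\tilde g$ this is a block with $\varphi=1/v$, in which the half-planes $H_j$ that we use are tame.

Since $1\leq F(r_1)\leq e^{\kappa+\ell+2}$, the block meets at most $A\Lambda$ sides of $\Gamma$, for some $A\geq1$ independent of $\Lambda$. Put
\[
R'=R+3+2000A.
\]
Now take $\Lambda$ large, and in particular so that $\Lambda^2/2\geq k(R'+1)$. Then take $\eps_2$ much smaller than both $\eps/\psi(R')$ and $1/R'$.

All further modifications are made to $\Lambda^2\tilde g$, over the interiors of the $H_j$, and $g'$ is the result divided by $\Lambda^2$. It is a Hadamard metric with $\Sec\leq-\Lambda^2/2$ outside $B(r_0)$. So (1) holds.

Transport $\omega$ to $\{r=r_1\}=\{v=2\}$, and then sweep it onto $\Gamma\times\RR$. Discard the paths that first leave the ball of radius $\ell$ around their starting point. For large $\Lambda$, the remaining paths stay in the block and in $B(R+2)$. This sweeping commutes with translations in $y$, and moves $y$ by a bounded amount. On the other hand, the $y$-density $\gamma$ is uniform on an interval of length at least $2\Lambda$. So for large $\Lambda$ there is a compactly supported integrable function $\rho_1$ on $\Gamma$, with $\int\rho_1=0$ and $\|\rho_1\|_1\leq4$, such that
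\begin{equation}\label{eq:inner}
\Bigl|h(p)-h(o)-\int h\,d(\rho_1\otimes\gamma)\Bigr|\lesssim\eps_1\psi(R+2)
\end{equation}
for all $h$ as in (2). The implied constant is absolute. If $\rho_1\neq0$, let $(\alpha_0,\beta_0)$ be the normalized positive and negative parts of $\rho_1\otimes\gamma$. Otherwise omit this pair.

For $0\leq i\leq N$, let $j_i$ be an integer nearest to the $s$-coordinate of $z_i$. Choose distinct numbers $y_1,\dots,y_N$ within $1$ of the common $y$-coordinate of the $z_i$. For $i\geq1$ and a small $\tau>0$, consider the points
\[
p_i=(j_0,1+\tau,y_i),\qquad q_i=(j_i,1+\tau,y_i).
\]
They lie just above the midpoints of two sides of $\Gamma$, within $g'$-distance $3$ of $z_0$ and $z_i$ respectively. For small $\tau$, Brownian motion sweeps them, up to $\eps_2$, to probability densities $\alpha_i,\beta_i$ supported very near these midpoints. By periodicity, we can take $\beta_i$ to be a translate of $\alpha_i$ in $s$.

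For each $i\geq0$, the densities $\alpha_i$ and $\beta_i$ have the same $y$-marginal. Different pairs lie over disjoint $y$-intervals.

\emph{Step 3: unwinding and merging.} Start at the leftmost side that carries mass, and pivot successively from $H_j$ to $H_{j+1}$ until $j+1=j_0$. We use Lemma \ref{lm:pivot}, with total error at most $\eps_2$.

Just before the $j$-th pivot, the mass from all sides of index at most $j$ lies on the ray $\partial H_j\setminus H_{j+1}$. After discarding a negligible part near the vertex, the pivot carries it isometrically to $\partial H_{j+1}\cap H_j$. The sector used lies in the closure of $H_j\setminus H_{j+1}$, apart from a thin collar. It is disjoint from the interior of $H_i$ for $i>j$, so later modifications do not affect it.

In this way the polygon is unwound onto the line $\partial H_{j_0}$. Every $(\alpha_i,\beta_i)$ becomes a balanced pair on the front with half-plane $H_{j_0}$. We put the origin at the midpoint of the last side. Then each pair is supported in $|x|<2A\Lambda$ and has mutually singular $x$-marginals. For $i\geq1$, the density $\alpha_i$ has not moved.

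Apply Corollary \ref{cor:merge} with error $\eps_2$ to each pair, in disjoint blocks. Let $K$ be the union of all the compact sets used. Each of its points has $g'$-distance at most
\[
R+2+500(2A\Lambda+1)/\Lambda<R'
\]
from $o$.

\emph{Step 4: the two estimates.} Let $h$ be as in (2). Then $|h(\cdot)-h(\cdot)|/(2\psi(R'))$ is a separation function on $K$. Corollary \ref{cor:merge} for the pair $(\alpha_0,\beta_0)$ gives
\[
\Bigl|\int h\,d(\rho_1\otimes\gamma)\Bigr|\lesssim\eps_2\psi(R').
\]
Together with \eqref{eq:inner}, this proves (2).

Let $f$ be as in (3). Since $\Lambda\geq1$, it defines a separation function $\Theta$ on $K$ for the metric $\Lambda^2g'$, with $c=6L_f$ and $D=L_f(1+2R')$. For $i\geq1$, the measure $\mu$ that Corollary \ref{cor:merge} produces from $\alpha_i$ is supported within $\dist_K$-distance $2$ of $p_i$. Lemma \ref{lm:coupling} gives $\Theta(p_i,q_i)\lesssim\eps_2$, and hence
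\[
\dist(f(p_i),f(q_i))\leq7L_f.
\]
By \eqref{eq:coarse}, it follows that $\dist(f(z_0),f(z_i))\leq15L_f$. Since the $z_i$ are $1$-dense, $\dist(f(z_0),f)\leq17L_f$ on $\partial B(R)$. This function is subharmonic, so the same bound holds on $B(R)$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Start with a metric of constant curvature $-k(2)$ and with $R_0=1$. Choose a sequence $p_1,p_2,\dots$ in the open unit ball that visits each point of a countable dense subset infinitely often. Apply Proposition \ref{prop:stage} repeatedly, at the $i$-th stage with $R=R_{i-1}$, $p=p_i$ and $\eps=1/i$, and put $R_i=R'$.

The ball $B(R_i)$ is never changed after the $i$-th stage, and $R_i\to\infty$. The union $M$ of these balls is therefore a complete simply connected manifold with $\Sec\leq-k(r)$. The balls are convex, so distances inside them do not change either.

Let $h$ be a harmonic function on $M$ with $|h|\leq C\psi(r)$. Then $|h(p_i)-h(o)|\leq C/i$ for all $i$. So $h$ is constant on the unit ball, and hence on $M$ by unique continuation. This proves (2).

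Let $f:M\to\HH^m$ be harmonic and coarsely Lipschitz. Then $\diam f(B(R_i))\leq34L_f$ for all $i$, so $f$ is bounded. By (2), bounded harmonic functions on $M$ are constant. It follows from a result of Kendall \cite{kendall-maps} that $f$ is constant, and we recall the argument.

For $z\in\HH^m$, the function $u_z=\dist(z,f)$ is bounded and subharmonic. So it converges almost surely along Brownian motion as time tends to the lifetime. The expected value of the limit is a bounded harmonic function of the starting point, and hence a constant $c(z)$. By martingale convergence, the limit equals $c(z)$ almost surely. Moreover $u_z\leq c(z)$.

Choose one Brownian path along which $u_z\to c(z)$ for all $z$ in a countable dense set. Let $z_*$ be a limit point of $f$ along this path. For these $z$ we have $c(z)=\dist(z,z_*)$, so $\dist(z,f)\leq\dist(z,z_*)$ everywhere. Letting $z\to z_*$ shows that $f\equiv z_*$. This proves (1).\qed

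\subsection{Proof of Corollary \ref{cor:main}}
A map at bounded distance from an unbounded coarsely Lipschitz map is itself unbounded and coarsely Lipschitz. By Theorem \ref{thm:main}(1), it cannot be harmonic.\qed

\begin{thebibliography}{99}
\bibitem{ancona} A.~Ancona, \emph{Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature}, Rev. Mat. Iberoamericana \textbf{10} (1994), 189--220.
\bibitem{anderson} M.~T. Anderson, \emph{The Dirichlet problem at infinity for manifolds of negative curvature}, J. Differential Geom. \textbf{18} (1983), 701--721.
\bibitem{atu} M.~Arnaudon, A.~Thalmaier and S.~Ulsamer, \emph{Existence of non-trivial harmonic functions on Cartan--Hadamard manifolds of unbounded curvature}, Math. Z. \textbf{263} (2009), 369--409; arXiv:0802.0966.
\bibitem{bh} Y.~Benoist and D.~Hulin, \emph{Harmonic quasi-isometric maps II: negatively curved manifolds}, J. Eur. Math. Soc. \textbf{23} (2021), 2861--2911.
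\bibitem{blp} A.~Bensoussan, J.-L. Lions and G.~Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, 1978.
\bibitem{bo} R.~L. Bishop and B.~O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. \textbf{145} (1969), 1--49.
\bibitem{borbely} A.~Borb\'ely, \emph{The nonsolvability of the Dirichlet problem on negatively curved manifolds}, Differential Geom. Appl. \textbf{8} (1998), 217--237.
\bibitem{cheng} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. \textbf{36} (1980), 147--151.
\bibitem{gw-embedding} R.~E. Greene and H.~Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier \textbf{25} (1975), 215--235.
\bibitem{gw} R.~E. Greene and H.~Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. 699, Springer, 1979.
\bibitem{hsu} E.~P. Hsu, \emph{Brownian motion and Dirichlet problems at infinity}, Ann. Probab. \textbf{31} (2003), 1305--1319.
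\bibitem{kendall-surface} W.~S. Kendall, \emph{Brownian motion on a surface of negative curvature}, S\'eminaire de Probabilit\'es XVIII, Lecture Notes in Math. 1059, Springer, 1984, 70--76.
\bibitem{kendall-maps} W.~S. Kendall, \emph{Probability, convexity, and harmonic maps with small image I: uniqueness and fine existence}, Proc. London Math. Soc. (3) \textbf{61} (1990), 371--406.
\bibitem{openai} OpenAI, \emph{One-sided negative sectional curvature and the holomorphic Liouville property}, preprint, 2026, github.com/openai/math.
\bibitem{sullivan} D.~Sullivan, \emph{The Dirichlet problem at infinity for a negatively curved manifold}, J. Differential Geom. \textbf{18} (1983), 723--732.
\bibitem{tosic} O.~To\v{s}i\'c, \emph{Harmonic projections in negative curvature}, arXiv:2203.02578.
\bibitem{tosic2} O.~To\v{s}i\'c, \emph{Harmonic projections in negative curvature II: large convex sets}, arXiv:2310.05796.
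\bibitem{yau} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982, 669--706.
\end{thebibliography}
\end{document}
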